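\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\V{{\mathcal V}}
\def\eps{{\varepsilon}}
\newcommand{\qed}{\hfill $\Box$\medskip}
\newcommand{\sch}[1]{\mathrm{Schur}_{#1}}

\begin{document}

\title{About property $(T_{Schur})$ without biinvariance for non-cocompact lattices of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Liao proved that biinvariant multipliers of slow growth on $Sp_4(\F_q[t])$, $q$ odd, converge at infinity. We prove an averaged form of this rigidity with no invariance assumption, for every arithmetic group of rank at least $2$ over a global field of any characteristic, and for arbitrary linear maps in place of multipliers. We deduce that Lafforgue's method cannot prove the Baum Connes conjecture without coefficients for these groups, even with representations that do not extend to the ambient group. We also deduce that their reduced $C^*$-algebras, in particular $C^*_r(SL_3(\Z))$, fail Grothendieck's approximation property.
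\end{abstract}

\section{Introduction}

V.~Lafforgue \cite{laff-ncg} isolated conditions common to the known proofs of surjectivity of the Baum Connes map. He showed that a rigidity property of Schur multipliers, property $(T_{Schur})$, rules them out for $SL_3(\mathbb Q_p)$ with suitable coefficients. Following \cite{laff-jncg}, B.~Liao \cite{liao} found an obstacle without coefficients for the lattice $Sp_4(\F_q[t])$, $q$ odd; see also \cite{liao2}. His theorem concerns functions which are biinvariant under a maximal compact subgroup of the ambient group $G$. Accordingly it only excludes homotopies made of representations of $G$. In this article we remove the ambient group from both statements and treat many more lattices. Among them is $SL_3(\Z)$, for which surjectivity is still open \cite{valette}.

Let $\Gamma$ be a discrete group, $L\Gamma$ its von Neumann algebra and $\tau$ its trace. We write $\|f\|_*$ for the norm of $f\in\C\Gamma$ in $C^*_r(\Gamma)$, $\|f\|_1$ for its $\ell^1$ norm, and $f(c)=\sum_\gamma f(\gamma)c(\gamma)$ for a function $c$ on $\Gamma$. Let $\C(S)$ be the space of functions supported in $S$, and $\sch{c}$ the pointwise multiplication by $c$. Given a length function with balls $B_n$, the Schur condition is
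\begin{equation}\label{schur}
\|\sch{c}f\|_*\leq Ce^{sn}\|f\|_*\qquad\forall n\in\N,\ \forall f\in\C(B_n).
\end{equation}
A discrete subgroup of $G$ has property $(T_{Schur},G,K)$ of \cite{liao} if, for every continuous length on $G$ and all small $s$, there is $\phi\in C_0(G)$ such that every $K$-biinvariant $c$ satisfying \eqref{schur} on the subgroup obeys $|c-c_\infty|\leq C\phi$ for some $c_\infty\in\C$. Without biinvariance one cannot expect a pointwise limit, since the indicator of a congruence subgroup satisfies \eqref{schur} with $C=1$, $s=0$. So we average.

\begin{defi}\label{def}
The group $\Gamma$ has property $(T^{av}_{Schur})$ if there are finitely supported probability measures $m_n$ on $\Gamma$, with $\max m_n\to0$, such that the following holds. For every length function there are $s,\eps,C_0>0$ such that every $c:\Gamma\to\C$ satisfying \eqref{schur} obeys $|m_n(c)-c_\infty|\leq C_0Ce^{-\eps n}$ for some $c_\infty\in\C$ and all $n$.
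\end{defi}

Call $\Gamma$ \emph{admissible} if it contains a subgroup $\Lambda$ isomorphic to a finite index subgroup of
$$\Gamma_0=SL_3(R)\ \text{ or }\ Sp_4(R),\qquad R=\Z\ \text{ or }\ \F_q[t]\quad(q\text{ arbitrary}).$$
For $2\le p<\infty$, a linear map $T:\C\Gamma\to L^p(L\Gamma)$ and a finite set $S$, put
$$c_T(\gamma)=\tau(\gamma^{-1}T(\gamma)),\qquad \|T\|_S=\sup\{\|Tf\|_{L^p}: f\in\C(S),\ \|f\|_*\leq1\}.$$
If $T=\sch{c}$ then $c_T=c$. Our main result is as follows.

\begin{thm}\label{main}
Every admissible group $\Gamma$ has property $(T^{av}_{Schur})$. More precisely, there are $p<\infty$, $\eps,C_0>0$, finite sets $S_n\subset\Lambda$ and probability measures $m_n$ on $S_n$, with $\max m_n\to0$, such that
\begin{equation}\label{cauchy}
|m_{n+1}(c_T)-m_n(c_T)|\leq C_0e^{-\eps n}\|T\|_{S_n}\qquad(n\geq1)
\end{equation}
for every linear map $T:\C\Gamma\to L^p(L\Gamma)$. For every length function on $\Gamma$ there is $\kappa$ such that $S_n\subset B_{\kappa n}$ for all $n\ge1$.
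\end{thm}

\noindent{\bf Remark.} Let $\mathbf G$ be a connected almost simple group of $k$-rank $\geq2$ over a global field $k$. Then every $S$-arithmetic subgroup of $\mathbf G(k)$, with $S$ non-empty and containing the archimedean places, is admissible. Indeed there is a $k$-morphism with finite kernel from $SL_3$ or $Sp_4$ to $\mathbf G$ \cite[I.1.6.2]{margulis}. It maps a finite index subgroup of the $S$-integral points into the given group \cite[I.3.1]{margulis}, and the $S$-integers contain $\Z$ or a polynomial ring. One avoids the kernel by passing to a congruence subgroup.
\medskip

The measures $m_n$ are not asymptotically invariant, as one sees in a finite quotient. The application to the Baum Connes conjecture therefore needs a second theorem. Recall that a subset $\mathcal N$ of the unit ball of $E^*$ is norming if $\|x\|=\sup_{\xi\in\mathcal N}|\xi(x)|$ for all $x\in E$.

\begin{thm}\label{projection}
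Let $\Gamma$ be admissible, with a length function. There is $s>0$ with the following property. Let $\pi$ be a representation of $\Gamma$ on a Banach space $E$, and $\mathcal N$ a norming set. Suppose that the coefficients $\gamma\mapsto\xi(\pi(\gamma)x)$, $\xi\in\mathcal N$, $\|x\|\leq1$, satisfy \eqref{schur} with a common constant $C$. Then there are finitely supported probability measures $\mu_n$ on $\Lambda$ such that $\pi(\mu_n)$ converges in norm to a projection onto the $\Lambda$-invariant vectors.
\end{thm}

A Banach space has the approximation property if its identity is a limit of finite rank operators, uniformly on compact sets. Lafforgue and de la Salle \cite{lds} proved that $C^*_r(SL_3(\Z))$ fails the operator space version of this property. Whether it fails the Banach space version is recorded as open in \cite{dls}. Since \eqref{cauchy} requires neither complete boundedness nor that $T$ be a multiplier, it answers this question.

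\begin{cor}\label{ap}
If $\Gamma$ is admissible, then $C^*_r(\Gamma)$ fails the approximation property. So does $L^r(L\Gamma)$ for $p\leq r<\infty$ and for the conjugate exponents.
\end{cor}

In particular the Fourier algebra of $\Gamma$ has no approximate unit bounded in multiplier norm. For simple Lie groups of higher rank this is a theorem of Haagerup \cite{haagerup}. Finally, we extend the pointwise theorem of \cite{liao} to characteristic $2$ and to $SL_3$.

\begin{thm}\label{radial}
Let $q$ be any prime power, and let $G$ be $Sp_4$ or $SL_3$ over $\F_q((1/t))$, with $K$ the group of points over $\F_q[[1/t]]$. Then $Sp_4(\F_q[t])$, its upper unitriangular subgroup $H$, and $SL_3(\F_q[t])$ have property $(T_{Schur},G,K)$.
\end{thm}

We do not treat non-cocompact lattices of $k$-rank one in simple groups of higher rank, and we do not know whether Theorem~\ref{main} holds for them. For general $S$-arithmetic groups the hypothesis on the $k$-rank cannot be dropped: $SL_2(\Z[1/2])$ is weakly amenable, so its reduced $C^*$-algebra has the approximation property. We have not optimized $p$.

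The measures $m_n$, and the scheme of changing their parameters inside nilpotent subgroups, come from the work of Oppenheim \cite{opp} on isometric representations of $SL_3(\Z)$ and of de Laat and de la Salle \cite{dlds} on $SL_3(\R)$ and $Sp_4(\R)$. Our new ingredient for Theorem~\ref{main} is Lemma~\ref{signs}, which makes each change of parameter valid for an arbitrary linear map. Its use of random signs is in the spirit of Szankowski \cite{sz}, and Corollary~\ref{ap} follows by Enflo's method of convergent traces \cite{enflo}. Theorem~\ref{projection} combines major arc approximations, as in the circle method, with bounded generation, whose use for property $(T)$ goes back to Shalom \cite{shalom}.

Section 2 contains the two applications. Theorems~\ref{main}, \ref{projection} and \ref{radial} are proved in sections 3, 4 and 5.

\section{Obstacles to the Baum Connes conjecture and to the approximation property}

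Let $\Gamma$ be a discrete subgroup of a reductive group $G$ over a local field, with a length function. In the form given in \cite[section 2]{liao}, Lafforgue's method requires the following data for every $s>0$.
\begin{itemize}
\item $(D1)$. A Banach algebra $\mathcal B_s\subset C^*_r(\Gamma)$, in which $\C\Gamma$ is dense, with $\|f\|_{\mathcal B_s}\leq C_se^{sn}\|f\|_*$ for $f\in\C(B_n)$.
\item $(D2)$. A homotopy $(E,\pi,\mathcal F)\in E^{ban}_{\Gamma,?}(\C,\C[0,1])$, with no growth condition, from $1$ to Kasparov's $\gamma$ element, and an element of $E^{ban}(\mathcal B_s,C^*_r(\Gamma)[0,1])$. The underlying pair $(\tilde E^<,\tilde E^>)$ of the latter completes $(\C(\Gamma,E^<),\C(\Gamma,E^>))$, and its actions and bracket extend the algebraic ones.
\item $(D3)$. The bracket maps each of $E^<,E^>$ isometrically into the $\C[0,1]$-dual of the other.
\item $(D4)$. $\|1\otimes\xi\|_{\tilde E^<}\leq\|\xi\|$ and $\|1\otimes x\|_{\tilde E^>}\leq\|x\|$ for $\xi\in E^<$, $x\in E^>$.
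\end{itemize}
As in \cite{liao}, the ends of the homotopy are the trivial representation and the usual cycle for $\gamma$. The latter lives on square integrable sections over a proper $\Gamma$-space, so no infinite subgroup fixes a non-zero vector of it. Condition $(D4')$ of \cite{liao} asks in addition that $\pi$ extend to $G$, with a maximal compact subgroup acting isometrically. We do not assume this.

\begin{prop}
If $\Gamma$ is admissible, then $(D1)$--$(D4)$ cannot be satisfied for small $s$.
\end{prop}

{\bf Proof.} We follow \cite{laff-ncg,liao}. Let $\|\xi\|,\|x\|\leq1$, $u\in[0,1]$ and $c(\gamma)=\langle\xi,\pi(\gamma)x\rangle(u)$. Then $\sch{c}f$ is the value at $u$ of $\langle1\otimes\xi,f(1\otimes x)\rangle$. By $(D1)$, $(D2)$ and $(D4)$, $c$ satisfies \eqref{schur} with $C=C_s$. By $(D3)$ the functionals $\langle\xi,\cdot\rangle(u)$ are norming for $E^>$, and the norm of $\pi(f)$ on either of $E^<,E^>$ is the supremum of $|f(c)|$ over these coefficients.

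By Theorem~\ref{projection}, $\pi(\mu_n)$ converges in $\mathcal L(E)$ to an idempotent $\mathsf p$ with $\pi(\gamma)\mathsf p=\mathsf p$ for $\gamma\in\Lambda$. The commutators $[\pi(\mu_n),\mathcal F]$ are compact, hence so is $[\mathsf p,\mathcal F]$. Thus $(\mathrm{Im}\,\mathsf p,\mathsf p\mathcal F\mathsf p)\in E^{ban}(\C,\C[0,1])$. At the first end $\mathsf p=1$ and the index is $1$. At the other end $\mathsf p=0$, since $\Lambda$ is infinite. This contradicts the homotopy invariance of the index. \qed

{\bf Proof of Corollary~\ref{ap} by Theorem~\ref{main}.}
Let $X$ be $C^*_r(\Gamma)$ or $L^r(L\Gamma)$ with $p\leq r<\infty$. The inclusions $C^*_r(\Gamma)\subset X\subset L^p(L\Gamma)$ are contractive. Hence $\beta(T)=\lim_nm_n(c_T)$ exists for every bounded operator $T$ on $X$. The set
$$\mathcal K=\bigcup_n\{f\in\C(S_n):\|f\|_*\leq e^{-\eps n/2}\}$$
is compact in $X$, and \eqref{cauchy} gives $|\beta(T)|\leq C'\sup_{f\in\mathcal K}\|Tf\|_X$ for a constant $C'$. Clearly $\beta(\mathrm{id})=1$.

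If $T=\varphi(\cdot)b$ has rank one, then $c_T(\gamma)=\varphi(\gamma)\tau(\gamma^{-1}b)$ belongs to $\ell^2(\Gamma)$. So $\beta(T)=0$, because $\max m_n\to0$. Therefore finite rank operators do not approximate the identity uniformly on $\mathcal K$. For the conjugate exponents, recall that a reflexive space has the approximation property if and only if its dual does. \qed

\section{Proof of Theorem~\ref{main}}

We first fix notations. The letters $\kappa$ (large) and $\eps$ (small) denote positive constants depending only on $\Gamma_0$, whose values may change from line to line. The sign $\lesssim$ hides a multiplicative constant.

Let $F=\R$ if $R=\Z$, and $F=\F_q((1/t))$ with $|t|=q$ otherwise. For $\theta\in F/R$, let $|\theta|$ be the least absolute value of a representative. Let $\chi$ be the standard character of $F/R$, so that the characters of $R$ are the maps $r\mapsto\chi(r\theta)$. For $N\geq1$ let $P(N)$ be the uniform probability on $R_N=\{r\in R:|r|\leq N\}$, and $\hat P_N$ its Fourier transform. For both rings,
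\begin{equation}\label{basic}
|\hat P_N(\theta)|\lesssim\frac1{N|\theta|},\qquad|1-\chi(r\theta)|\lesssim|r||\theta|,\qquad\|\delta_r*P(N)-P(N)\|_1\lesssim\frac{|r|}N .
\end{equation}

The \emph{size} of $\gamma\in\Gamma_0$ is the largest absolute value of its entries. By \cite{lmr}, the word length of $\gamma$ is $\lesssim1+\log(\text{size of }\gamma)$. We write $\|T\|_N$ for $\|T\|_S$ when $S$ is the set of elements of size $\leq N$.

Let $h=3$ for $SL_3$ and $h=4$ for $Sp_4$. Number the roots by $i\in\Z/2h\Z$ in circular order, the root $1$ being short if $h=4$. Let $x_i:R\to\Gamma_0$ be the root subgroups and $P_i(N)$ the image of $P(N)$ under $x_i$. A \emph{window} is a set of $h$ consecutive roots. It has two \emph{ends}, and its other roots are \emph{inner}.

A window generates a conjugate $U$ of the upper unitriangular group. Let $y$ be the root subgroup of one end, the short one if $h=4$. The other roots generate an abelian normal subgroup $A=R^{d+1}$, $d=h-2$. Its coordinates $a_0,\dots,a_d$ are numbered starting from the other end. After changes of sign in the parametrizations,
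\begin{equation}\label{action}
y(r)^{-1}(a_0,a_1,a_2)\,y(r)=(a_0,\ a_1+ra_0,\ a_2+2ra_1+r^2a_0).
\end{equation}
Here and below the last coordinate is omitted when $d=1$. The dual action on $\hat A=(F/R)^{d+1}$ is
$$\theta^r=(\theta_0+r\theta_1+r^2\theta_2,\ \theta_1+2r\theta_2,\ \theta_2).$$
Thus for $\nu\in\C A$ we have $\nu y(r)=y(r)\nu_r$ with $\hat\nu_r(\theta)=\hat\nu(\theta^r)$.

\begin{prop}\label{move}
There are $p,\eps,\kappa$ such that the following holds for $N\geq2$. Let $f$ be the product of the $P_i(N^{n_i})$ over a window, in increasing or decreasing order, with $1\leq n_i\leq6$. Let $\sigma$ be the sum of the exponents of the two ends. Let $f'$ be another such product, obtained by changing the exponent of one inner root, and assume that its old and new values are $\leq\sigma-\frac12$. Then for all $g,g'\in\Gamma_0$ of size $\leq N^{30}$ and all linear $T:\C\Gamma_0\to L^p(L\Gamma_0)$,
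$$|(g(f-f')g')(c_T)|\lesssim N^{-\eps}\|T\|_{N^\kappa}.$$
\end{prop}

{\bf Proof of Theorem~\ref{main} by Proposition~\ref{move}.}
Suppose first that $\Gamma=\Lambda=\Gamma_0$. Take as base exponents
$$(n_1,\dots,n_{2h})=(1,3,1,1,3,1)\quad\text{or}\quad(1,5,3,1,1,5,3,1),$$
and let $M=n_2=n_{h+2}$ be the largest one. With $N=e^n$, define
$$m_n^+=P_1(N^{n_1})\cdots P_h(N^{n_h}),\qquad m_n^-=P_{h+1}(N^{n_{h+1}})\cdots P_{2h}(N^{n_{2h}}),$$
and $m_n=m_n^+m_n^-$. Then $\max m_n\lesssim e^{-n}$.

We need two elementary facts. They remain valid if each exponent is increased by at most $1/10$.
\begin{itemize}
\item[(a)] Permuting the factors of $m_n^+$ or of $m_n^-$ changes it by $\lesssim N^{-1/2}$ in $\ell^1$.
\item[(b)] Left translation of $m_n^\pm$ by an element of size $\leq L$ of its own window group changes it by $\lesssim L^\kappa N^{-1/2}$ in $\ell^1$.
\end{itemize}
For (a), move $y(r)$ to the far left using \eqref{action}. This shifts $a_1$, whose range is at least $N^3$, by $\lesssim N^{2.2}$. It then shifts $a_2$, whose range is at least $N^5$, by $\lesssim N^{4.2}$. Conclude by \eqref{basic}. The same computation gives (b).

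We may assume $n$ large. To pass from $m_n$ to $m_{n+1}$ we must give each exponent the new value $n_i(1+1/n)\leq n_i+1/10$. Every window used below has $\sigma\geq M+1$, so Proposition~\ref{move} allows any change of its inner exponents within $[1,M+\frac12]$. The factors outside the window are probability measures, and we average over them.
\begin{enumerate}
\item Using the windows $(2,\dots,h+1)$ and $(3,\dots,h+2)$, raise $n_h$ and $n_{h+1}$ to $M$.
\item Using $(1,\dots,h)$ and $(h+1,\dots,2h)$, give the inner exponents of these two windows their new values.
\item Using the windows of step 1, give $n_h$ and $n_{h+1}$ their new values.
\item Reverse each half by (a). The roots now appear in the order $h,\dots,1,0,\dots,1-h$. Using the windows $(2,1,\dots,3-h)$ and $(1,0,\dots,2-h)$, give $n_1$ and $n_0=n_{2h}$ their new values. Reverse each half again.
\end{enumerate}
Each change costs $\lesssim N^{-\eps}\|T\|_{N^\kappa}$. For the reversals this holds because $|c_T(\gamma)|\leq\|T\|_{\{\gamma\}}$. This proves \eqref{cauchy}, with $S_n$ the set of elements of size $\leq e^{\kappa n}$.

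In general, let $E_\Lambda$ denote restriction of Fourier coefficients to $\Lambda$. It is contractive on the reduced $C^*$-algebras and on the $L^p$ spaces of $\Gamma$ and $\Gamma_0$. Apply the case just proved to $E_\Lambda TE_\Lambda:\C\Gamma_0\to L^p(L\Gamma_0)$, whose diagonal is $1_\Lambda c_T$. We get \eqref{cauchy} for the restricted measures $m_n|_\Lambda$ and the sets $S_n\cap\Lambda$. In particular, taking $T=\mathrm{id}$, the masses $m_n(\Lambda)$ converge exponentially fast. They are bounded below, since $\Lambda$ meets each root subgroup in a subgroup of finite index. So \eqref{cauchy} also holds for $m_n|_\Lambda/m_n(\Lambda)$.

Any length function on $\Gamma$ is dominated on $\Lambda$ by a multiple of the word length. This gives the assertion on $S_n$. Property $(T^{av}_{Schur})$ follows by taking $T=\sch{c}$ and summing \eqref{cauchy}. \qed

Proposition~\ref{move} rests on two lemmas. The first is a variant of a classical lemma of Vinogradov. We prove it in order to cover all characteristics.

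\begin{lem}\label{dioph}
There is $\kappa_0$ with the following property. Let $0<\delta\leq\frac12$, $L\geq\delta^{-\kappa_0}$, $0<\eta\leq\delta^{\kappa_0}$ and $\theta\in\hat A$. Suppose that $|(\theta^r)_0|\leq\eta$ for a proportion at least $\delta$ of the $r\in R_L$. Then there is $D\in R$, $0<|D|\leq\delta^{-\kappa_0}$, with
$$|D(\theta^r)_j|\leq\delta^{-\kappa_0}\eta L^{-j}\qquad\forall r\in R_L,\ 1\leq j\leq d.$$
\end{lem}

{\bf Proof.} Let $Z$ be the set of these $r$, and put $\theta_2=0$ if $d=1$. Let $b=2$ if $R=\Z$ and $b=q$ otherwise. A block of order $k$ is an interval of $b^k$ integers, or a coset of the polynomials of degree $<k$. The set $R_L$ lies in a block $I_m$ with at most twice as many elements. Splitting repeatedly and keeping the densest part, we find blocks $I_m\supset\dots\supset I_0=\{r_0\}$ in each of which $Z$ has density $\geq\delta/2$.

Let $k_0\leq m$ be the least integer for which $\delta b^{k_0}$ exceeds a large constant. For $k_0\leq k\leq m$, choose three points of $(Z\cap I_k)-r_0$ with mutual distances $\gtrsim\delta b^k$. They have absolute value $\leq b^k$, and satisfy $|\theta'_0+r\theta'_1+r^2\theta'_2|\leq\eta$ with $\theta'=\theta^{r_0}$.

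Let $D$ be the Vandermonde determinant of the three points for $k=k_0$. Then $0<|D|\lesssim\delta^{-3}$, and multiplying by the adjugate matrix gives $|D\theta'_j|\lesssim\delta^{-3}\eta$. Let $\psi_j\in F$ be the smallest representative of $D\theta_j'$, and $\psi(r)=\psi_0+\psi_1r+\psi_2r^2$. We claim that
$$\max_j|\psi_j|b^{kj}\lesssim\delta^{-5}\eta\qquad(k_0\leq k\leq m).$$
This is true for $k_0$. If it is true for $k-1$, then $|\psi(r)|<\frac12$ for $|r|\leq b^k$, since $\eta\leq\delta^{\kappa_0}$. Hence $|\psi(r)|\leq|D|\eta$ at the three points chosen for $k$. Lagrange interpolation gives the claim for $k$, with a constant that does not depend on the previous step.

Take $k=m$ and use $(\theta^r)_1=\theta'_1+2(r-r_0)\theta'_2$. Constants are absorbed by powers of $1/\delta$. \qed

For $\nu\in\C A$, and with $\E_r$ the average over $R_L$, put
$$\rho(\nu)=\sup_\theta\E_r|\hat\nu(\theta^r)|^2,\qquad\rho'(\nu)=\int_{\hat A}\sup_{\zeta\in\hat A}\E_r|\hat\nu(\zeta+\theta^r)|^2\,d\theta .$$
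We write $P_y(L)$ for the image of $P(L)$ under $y$.

\begin{lem}\label{signs}
Let $p$ be a positive multiple of $4$, let $N\geq2$ and $L\leq N^6$, and let $\nu\in\C A$ be supported in $(R_{N^6})^{d+1}$. For every linear $T:\C\Gamma_0\to L^p(L\Gamma_0)$,
$$|(\nu P_y(L))(c_T)|\leq C_pN^{\kappa/p}\,(\rho(\nu)+\rho'(\nu))^{1/2}\,\|T\|_{N^\kappa},$$
where $\kappa$ does not depend on $p$.
\end{lem}

{\bf Proof.} Let $l$ be the cardinality of $R_L$. Let $J\in\C A$ be the indicator of a box $(R_{N^\kappa})^{d+1}$ containing the supports of all $\nu_r$, $r\in R_L$. For $\theta\in\hat A$, let $\nu_{r,\theta}$ and $J_\theta$ be the pointwise products of $\nu_r$ and $J$ with the character $\theta$. With independent random signs $\omega_r$, set
$$u=\sum_{r\in R_L}\omega_r\,y(r)\nu_{r,\theta},\qquad v=\sum_{r\in R_L}\omega_r\,y(r)J_\theta .$$
Averaging over $\omega$ and $\theta$ kills all off-diagonal terms, so
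\begin{equation}\label{trace}
\int_{\hat A}\E_\omega\,\tau(v^*Tu)\,d\theta=\sum_{r}\sum_{a\in A}\nu_r(a)c_T(y(r)a)=l\cdot(\nu P_y(L))(c_T).
\end{equation}

Let $p'$ be the conjugate exponent. We have $\E_\omega v^*v=lJ_\theta^*J_\theta$, and $x\mapsto x^{p'/2}$ is operator concave. With the bound \eqref{basic} on the Dirichlet kernel this gives
\begin{equation}\label{output}
(\E_\omega\|v\|_{L^{p'}}^{p'})^{1/p'}\leq l^{1/2}\|\hat J\|_{L^{p'}(\hat A)}\leq C_p\,l^{1/2}N^{\kappa/p}.
\end{equation}

To bound $u$, write $p=4k$. The support of $(u^*u)^k$ consists of products of $2k$ elements of $U$ of size $\leq N^\kappa$. By unipotence it has at most $C_pN^{\kappa'}$ elements, with $\kappa'$ independent of $k$. Hence
$$\|u\|_*^{2k}\leq\|(u^*u)^k\|_1\leq C_pN^{\kappa'/2}\|(u^*u)^k\|_{\ell^2}=C_pN^{\kappa'/2}\|u\|_{L^p}^{2k}.$$
Put $u_r=y(r)\nu_{r,\theta}$. The noncommutative Khintchine inequality \cite{lpp} implies
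$$(\E_\omega\|u\|_{L^p}^p)^{1/p}\leq C_p\Big(\Big\|\sum u_r^*u_r\Big\|_*+\Big\|\sum u_ru_r^*\Big\|_*\Big)^{1/2}.$$
Both sums lie in $\C A$. Their Fourier transforms at $\zeta$ are $\sum_r|\hat\nu((\zeta+\theta)^r)|^2$ and $\sum_r|\hat\nu(\zeta+\theta^r)|^2$. Therefore
\begin{equation}\label{input}
\int_{\hat A}(\E_\omega\|u\|_*^p)^{1/p}d\theta\leq C_p\,l^{1/2}N^{\kappa/p}(\rho(\nu)+\rho'(\nu))^{1/2}.
\end{equation}
Finally $|\tau(v^*Tu)|\leq\|T\|_{N^\kappa}\|u\|_*\|v\|_{L^{p'}}$. Combine \eqref{trace}, \eqref{output} and \eqref{input} by H\"older's inequality. \qed

{\bf Proof of Proposition~\ref{move}.}
Replacing $T$ by $x\mapsto g^{-1}T(gxg')g'^{-1}$, we may assume $g=g'=1$. Replacing it if necessary by $x\mapsto T(x^*)^*$, which reverses the order of the factors, we may assume $f-f'=\nu P_y(L)$ with $\nu\in\C A$.

Let $N_0$ be the range of $a_0$, let $a_j$ be the coordinate that is changed, and let $N'$ be the larger of its two ranges. By hypothesis $N'\leq N_0LN^{-1/2}$. Put $\delta=N^{-\eps_0}$ with $\eps_0$ small. We may assume $N$ large. We have $|\hat\nu|\leq2$, and by \eqref{basic} $|\hat\nu(\theta)|\lesssim\delta$ unless
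\begin{equation}\label{region}
|\theta_0|\leq\frac1{\delta N_0}\quad\text{and}\quad\frac\delta{N'}\leq|\theta_j|\leq\frac1{\delta N}.
\end{equation}

Suppose that $\theta^r$ satisfies \eqref{region} for a proportion $\geq\delta$ of the $r\in R_L$. Take $D$ from Lemma~\ref{dioph} with $\eta=1/(\delta N_0)$. For such an $r$ we have $|D||(\theta^r)_j|<\frac12$, so there is no reduction modulo $R$ in the product, and
$$\frac\delta{N'}\leq|(\theta^r)_j|\leq|D(\theta^r)_j|\leq\frac{\delta^{-\kappa_0-1}}{N_0L}.$$
This is impossible for small $\eps_0$. Hence $\rho(\nu)\lesssim\delta$.

Next, for every $\zeta$,
$$\Pr_r\big(|(\zeta+\theta^r)_0|\leq\eta\big)^2\leq\Pr_{r,r'}\big(|(\theta^r-\theta^{r'})_0|\leq2\eta\big).$$
For $r\neq r'$ and $\theta$ uniform in $\hat A$, the element $(\theta^r-\theta^{r'})_0=(r-r')\theta_1+(r^2-r'^2)\theta_2$ is uniform in $F/R$. So the right side has integral $\lesssim L^{-1}+\eta$, and $\rho'(\nu)\lesssim\delta^2+(L^{-1}+\eta)^{1/2}\lesssim\delta$. Apply Lemma~\ref{signs} with $\kappa/p\leq\eps_0/4$. \qed

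\section{Proof of Theorem~\ref{projection}}

It suffices to treat $\Gamma=\Lambda=\Gamma_0$. Indeed, induce $\pi|_\Lambda\oplus1$ from $\Lambda$ to $\Gamma_0$, with the maximum norm. The new coefficients are bounded sums of two-sided translates of the old ones, restricted to $\Lambda$ and extended by zero. So they satisfy \eqref{schur} for the word length, with $s$ multiplied by a constant. Let $\mu_n$ be given by the theorem for $\Gamma_0$. Taking the corner at the trivial coset, we see that $\pi(\mu_n|_\Lambda)$ converges to an operator with $\Lambda$-invariant range. The summand $1$ shows that $\mu_n(\Lambda)\to[\Gamma_0:\Lambda]^{-1}$. It remains to normalize.

From now on we identify $f\in\C\Gamma_0$ with $\pi(f)$, and $\|\cdot\|$ is the operator norm. The constants hidden in $\lesssim$ may depend on $\pi$. The exponents $\eps,\kappa$ depend neither on $\pi$ nor on $s$. Only boundedly many of them occur, and $s$ is chosen small at the end.

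A window group $U$ is amenable, so $|f(c)|\leq\|\sch{c}f\|_*$ for $f\in\C U$. Thus for $f$ supported on elements of size $\leq N$,
\begin{equation}\label{transfer}
\|f\|\lesssim N^{\kappa s}\|f\|_1,\qquad\text{and}\qquad\|f\|\lesssim N^{\kappa s}\|f\|_*\ \text{ if }f\in\C U.
\end{equation}
By Theorem~\ref{main}, $m_n$ converges in norm to an operator $\Pi$, with $\|\Pi-m_n\|\lesssim e^{-\eps n}$. We shall show that the orbit $\Gamma_0\Pi$ is precompact.

For $Q\geq1$ let $\Theta_Q$ be the set of $\theta\in F/R$ killed by some $D\in R$ with $0<|D|\leq Q$. It has $\lesssim Q^2$ elements, at mutual distances $\geq Q^{-2}$. For $N\geq Q^{10}$ and $r\in R$ put
$$P_i^\theta(N)=\E_{a\in R_N}\chi(-a\theta)x_i(a),\qquad K_i^r(Q,N)=\sum_{\theta\in\Theta_Q}\chi(r\theta)P_i^\theta(N),$$
and $K_i=K_i^0$. By \eqref{basic}, if $\theta$ is the point of $\Theta_Q$ closest to $\zeta$, then
\begin{equation}\label{kernel}
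\hat K_i^r(\zeta)=\chi(r\theta)\hat P_N(\zeta-\theta)+O(Q^4/N).
\end{equation}
Consequently $\|K_i^r\|_1\lesssim Q^2$, $\|K_i^r\|_*\lesssim1$, and
\begin{equation}\label{kernel2}
|\hat K_i^r(\zeta)-\chi(r\theta)|\lesssim N|\zeta-\theta|+Q^4/N\qquad\text{for every }\theta\in\Theta_Q.
\end{equation}

Call a bounded set $\V$ of operators \emph{$i$-regular} if
$$\sup_{v\in\V}\|(1-K_i(Q,N))v\|\lesssim N^{\kappa s}Q^{-\eps}\qquad\forall Q\geq1,\ N\geq Q^{10}.$$
Call it \emph{regular} if it is $i$-regular for every $i$. These properties pass to the closed convex hull.

\begin{prop}\label{regular}
The set $\{\Pi\}$ is regular. If $\V$ is regular, then so is $x_i(R)\V$ for every $i$.
\end{prop}

\begin{lem}\label{long}
If $\V$ is $i$-regular, then $\|x_i(r)v-K_i^r(Q,Q^{10})v\|\lesssim Q^{-\eps}$, uniformly in $r\in R$, $Q\geq1$ and $v\in\V$.
\end{lem}

{\bf Proof of Theorem~\ref{projection} by Proposition~\ref{regular} and Lemma~\ref{long}.}
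Every element of $\Gamma_0$ is a product of boundedly many elements $x_i(r)$. This is proved in \cite{ck,tavgen} for $\Z$, and in \cite{nica} and \cite[Theorem A]{kpv} for $\F_q[t]$. So a bounded number of applications of Proposition~\ref{regular} shows that $\Gamma_0\Pi$ is regular. Its closed convex hull $\mathcal C$ is then regular too.

For fixed $Q$, the operators $K_i^r(Q,Q^{10})$, $r\in R$, form a bounded subset of a finite dimensional space. By Lemma~\ref{long}, $x_i(R)$ therefore acts equicontinuously on $\mathcal C$, and $x_i(R)\V$ is precompact whenever $\V\subset\mathcal C$ is. By bounded generation again, $\mathcal C$ is compact and $\Gamma_0$ acts equicontinuously on it.

By Kakutani's theorem \cite[Theorem 5.11]{rudin}, an equicontinuous group of affine maps of a compact convex set has a fixed point. Let $\mathsf p\in\mathcal C$ be such a point. Its range consists of invariant vectors. It is a norm limit of finitely supported probability measures, so it is the identity on invariant vectors. \qed

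{\bf Proof of Lemma~\ref{long}.}
Let $g$ be either $K_i^r(2Q,(2Q)^{10})-K_i^r(Q,Q^{10})$, or $x_i(r)-K_i^r(Q,Q^{10})$ in the case $|r|\leq Q$. Then $g$ is supported on elements of size $\lesssim Q^{10}$, and $\|g\|_*\lesssim1$. By \eqref{kernel2}, $|\hat g(\zeta)|\lesssim Q^{10}|\zeta-\theta|+Q^{-6}$ for all $\theta\in\Theta_Q$. With $K=K_i(Q,Q^{20})$, \eqref{kernel} and \eqref{basic} give $\|gK\|_*\lesssim Q^{-6}$. By \eqref{transfer},
$$\|gv\|\leq\|g\|\,\|(1-K)v\|+\|gK\|\,\|v\|\lesssim Q^{\kappa s}(Q^{-\eps}+Q^{-6})\lesssim Q^{-\eps/2}.$$
Sum over $Q,2Q,4Q,\dots$ until $|r|$ is exceeded. \qed

Proposition~\ref{regular} follows from one more estimate in a window group.

\begin{lem}\label{two-ends}
There are $\eps,\kappa$ with the following property. Let $i,i'$ be the ends of a window, in either order, and let $k$ be any root of this window. Let $Q\geq1$, $N\geq Q^{10}$, $N',N''\geq N^\kappa$ and $\alpha,\beta\in\Theta_{Q^\eps}$. Let $u\in U$ have size $\leq N$. Then
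$$\|(1-K_k(Q,N))\,u\,P_i^\alpha(N')P_{i'}^\beta(N'')\|_*\lesssim Q^{-\eps}.$$
\end{lem}

{\bf Proof of Proposition~\ref{regular} by Lemma~\ref{two-ends}.}
Keep the notation of the lemma, and put $Q_1=Q^{\eps/4}$, $N_1=N^\kappa$. For an operator $w$, split $w=K_{i'}(Q_1,N_1)w+(1-K_{i'}(Q_1,N_1))w$. Apply the lemma and \eqref{transfer} to the $\lesssim Q_1^2$ terms of the first part. For $N'\geq N_1$ and $\alpha\in\Theta_{Q_1}$ we obtain
\begin{multline}\label{step}
\|(1-K_k(Q,N))uP_i^\alpha(N')w\|\\ \lesssim (N')^{\kappa s}\big(Q_1^{-2}\|w\|+\|(1-K_{i'}(Q_1,N_1))w\|\big).
\end{multline}

\emph{Step 1. If $\V$ is regular for both ends of a window, then for all roots $k$ of the window, all $u\in U$ of size $\leq N$ and all $v\in\V$,}
\begin{equation}\label{spread}
\|(1-K_k(Q,N))uv\|\lesssim N^{\kappa s}Q^{-\eps}.
\end{equation}
Let $Q_2$ be a small power of $Q_1$. Replacing $v$ by $K_i(Q_2,N_1)v$ costs $\lesssim N^{\kappa s}Q_2^{-\eps}$. By \eqref{step}, each of the $\lesssim Q_2^2$ resulting terms is $\lesssim N^{\kappa s}Q_1^{-\eps}$. This proves \eqref{spread}.

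\emph{Step 2. If $\V$ is regular, so is $x_i(R)\V$.}
This set is bounded, by Lemma~\ref{long} with $Q=1$. If $k$ is not opposite to $i$, some window contains both. Let $Q_0$ be a small power of $Q$, and use Lemma~\ref{long} to replace $x_i(r)v$ by $K_i^r(Q_0,Q_0^{10})v$. The measure $K_i^r(Q_0,Q_0^{10})$ has $\ell^1$ norm $\lesssim Q_0^2$ and is supported on elements of size $\leq N$. So \eqref{spread} gives
$$\|(1-K_k(Q,N))x_i(r)v\|\lesssim N^{\kappa s}(Q_0^{-\eps}+Q_0^2Q^{-\eps}),$$
and $x_i(R)\V$ is $k$-regular. The root opposite to $i$ is an inner root of some window. The ends of that window have just been treated, so Step 1 applies to it with $u=1$.

\emph{Step 3. The set $\{\Pi\}$ is regular.}
By (b) and \eqref{transfer}, $x_i(r)\Pi=\Pi$ for $1\leq i\leq h$. By \eqref{kernel}, $\Pi$ is therefore $i$-regular for these roots. By Step 1 it remains to treat the roots $h+1$ and $2h$. The reflection $i\mapsto h+1-i$ exchanges them, and the argument below is symmetric, so we treat $h+1$.

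Given $(Q,N)$, choose $n$ with $e^n$ comparable to a large fixed power of $N$. Write $P_i$ for the factors of $m_n^+$. By (a),
$$\|\Pi-P_2P_3\cdots P_hP_1m_n^-\|\lesssim e^{-\eps n}.$$
We remove the factors $P_i$ from left to right by \eqref{step}, with $u=1$ and $\alpha=0$. The triples $(i,i',k)$ used are successively
$$(2,h+1,h+1),\qquad(i,\,i+h-1,\,i+h-2)\ \text{ for }i=3,\dots,h,$$
and finally $(2h+1,\,h+2,\,2h-1)$, where $2h+1$ is the root $1$. In each triple $i,i'$ are the ends of a window containing $k$, and $i'$ is the $k$ of the next triple. Each application replaces $(Q,N)$ by $(Q_1,N_1)$. The condition $N'\geq N_1$ holds each time by the choice of $n$. After $h$ applications we get
$$\|(1-K_{h+1}(Q,N))\Pi\|\lesssim e^{\kappa sn}\big(Q^{-\eps}+\|(1-K_{h+2}(\tilde Q,\tilde N))m_n^-\|\big),$$
where $\tilde Q$ and $\tilde N$ are fixed powers of $Q$ and $N$. By (b) and \eqref{kernel},
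$$\|(1-K_{h+2}(\tilde Q,\tilde N))m_n^-\|_1\lesssim\tilde Q^{-6}+\tilde N^\kappa e^{-n/2}\lesssim\tilde Q^{-6}.$$
Since $e^n\lesssim N^\kappa$, \eqref{transfer} finishes the proof. \qed

We record a consequence of the Cauchy--Schwarz inequality. Let $f_r$ be finitely many functions of finite support on an abelian subgroup, let $\gamma_r\in\Gamma_0$ and $|w_r|\leq1$. Then
\begin{equation}\label{cs}
\|\E_rw_r\gamma_rf_r\|_*^2\leq\|\E_rf_r^*f_r\|_*=\sup_\theta\E_r|\hat f_r(\theta)|^2 .
\end{equation}

{\bf Proof of Lemma~\ref{two-ends}.}
In this proof the indices $0,\dots,d$ refer to the coordinates of $A$. After renaming, the two factors are $P_0^\alpha(N_0)$ and $P_y^\beta(L)$, with $N_0,L\geq N^\kappa$. Let $\delta=Q^{-\eps_0}$ with $\eps_0$ small; we may assume $\delta\leq\frac12$. Put
$$Q'=\delta^{-\kappa_0},\qquad N_j=\delta^{\kappa_0+2}N_0L^j\ \ (1\le j\le d),\qquad\mathbf K=\prod_{j=1}^dK_j(Q',N_j),$$
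and $\nu=(1-\mathbf K)P_0^\alpha(N_0)$.

We claim that $\rho(\nu)\lesssim\delta$. Fix $\theta$. We have $|\hat\nu|\lesssim1$, and $|\hat\nu(\theta^r)|\lesssim\delta$ unless $|(\theta^r)_0-\alpha|\leq1/(\delta N_0)$. If this last inequality holds for a proportion less than $\delta$ of the $r\in R_L$, we are done. Otherwise apply Lemma~\ref{dioph} to $\theta-(\alpha,0,0)$. It shows that for all $r\in R_L$ and $j\geq1$, $(\theta^r)_j$ is within $\delta/N_j$ of $\Theta_{Q'}$. Then $|1-\hat{\mathbf K}(\theta^r)|\lesssim\delta$ by \eqref{kernel2}, and the claim follows.

By \eqref{cs}, $\|\nu P_y^\beta(L)\|_*\lesssim\delta^{1/2}$. The same holds for its adjoint $P_y^\beta(L)\nu$. Up to this error, the product of the two factors is a sum of $\lesssim Q'^4$ terms of the form
$$b=\mu P_y^\beta(L)\quad\text{or}\quad b=P_y^\beta(L)\mu,\qquad\mu=P_0^\alpha(N_0)\prod_{j=1}^dP_j^{\alpha_j}(N_j),\quad\alpha_j\in\Theta_{Q'}.$$
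Fix such a term. If $\eps,\eps_0$ are small, some $D\in R$ with $0<|D|\leq Q$ kills $\alpha,\beta$ and all $\alpha_j$.

Let $g\in U$ be congruent to $1$ modulo $D$. Write $g$ as a product of some $y(r)$ and some $a\in A$, and suppose that $r$ and the coordinates of $a$ have absolute value $\leq W$, with $W\geq1$. They are multiples of $D$. Left translation by $g$ shifts the coordinates in $b$ by multiples of $D$, so it does not affect the characters. We bound these shifts using \eqref{action}.
\begin{itemize}
\item If $b=\mu P_y^\beta(L)$, then $y(r)$ shifts the $y$ coordinate by $\leq W$, $a_1$ by $\lesssim WN_0$, and $a_2$ by $\lesssim WN_1+W^2N_0$. The element $a$ shifts each $a_j$ by $\leq W$.
\item If $b=P_y^\beta(L)\mu$, then $y(r)$ shifts only the $y$ coordinate, and $a$ shifts $a_j$ by $\lesssim WL^j$.
\end{itemize}
Comparing with the ranges $L$ and $N_j$, \eqref{basic} gives
$$\|gb-b\|_1\lesssim W^2\delta^{-\kappa_0-2}/\min(N_0,L).$$

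Let $P'$ be the law of $x_k(Da)$ for $a$ uniform in $R_{N^2}$. The elements $u^{-1}x_k(Da)u$ are congruent to $1$ modulo $D$, and their coordinates are bounded by a constant times a fixed power of $N$. So if the $\kappa$ of the lemma is large enough, $\|P'ub-ub\|_1\lesssim1/N$. On the other hand, by \eqref{kernel2} and \eqref{basic},
$$|1-\hat K_k(\zeta)|\lesssim N|D\zeta|+Q^{-6},\qquad|\hat P'(\zeta)|\lesssim\min\big(1,(N^2|D\zeta|)^{-1}\big).$$
Hence $\|(1-K_k)P'\|_*\lesssim Q^{-6}$, and so $\|(1-K_k)ub\|_*\lesssim Q^{-6}$. The total is $\lesssim\delta^{1/2}+Q'^4Q^{-6}\lesssim Q^{-\eps}$. \qed

\section{Proof of Theorem~\ref{radial}}

Let $c$ be $K$-biinvariant and satisfy \eqref{schur} with $C=1$ and $s$ small. Let $\|g\|$ be the size of $g$. Any continuous length on $G$ is $\lesssim1+\log\|g\|$. We compare the values of $c$ on neighbouring double cosets, with errors exponentially small in $\log\|g\|$. Summing these errors along paths to infinity gives $|c(g)-c_\infty|\lesssim\|g\|^{-\eps}$. Every double coset meets the discrete group, so \eqref{schur} takes care of the bounded part.
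\medskip

{\bf The case of $SL_3$.}
The double cosets are labelled by $a=\log_q\|g\|$ and $b=\log_q\|g^{-1}\|$, with $a\leq2b$ and $b\leq2a$. Let $b$ be large and $b/2\leq a\leq b$. Put $k=\max(0,a-\lfloor3b/4\rfloor)$, and consider
$$g=\begin{pmatrix}1&0&0\\t^k&1&0\\0&0&1\end{pmatrix}\begin{pmatrix}1&x&z\\0&1&y\\0&0&1\end{pmatrix},\qquad g^{-1}=\begin{pmatrix}1+t^kx&-x&xy-z\\-t^k&1&-y\\0&0&1\end{pmatrix}.$$
Take $\deg x=\lceil b/2\rceil$ and $\deg y=\lfloor b/2\rfloor$. Then $g$ has label $(a,b)$ if $\deg z=a-k$, and label $(a+1,b)$ if $\deg z=a-k+1$.

The uniform measure on the polynomials of a given degree is an affine combination of two measures $P(\cdot)$, with bounded coefficients. So Proposition~\ref{move} applies, with $N=q^{b/3}$ and the window of the entries $y,z,x$. Indeed $\sigma$ is close to $3$, and the inner exponent is at most $9/4+o(1)$. We obtain $|c(a,b)-c(a+1,b)|\lesssim q^{-\eps b}$. Taking the inverse transpose exchanges $a$ and $b$. These two moves join any label to the diagonal, and $(b,b)$ to $(b+1,b+1)$.
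\medskip

{\bf The case of $Sp_4$.}
It suffices to treat $H$. As in \cite{liao}, the double cosets are labelled by $i\geq j\geq0$, where $\|g\|=q^i$ and $\|\wedge^2g\|=q^{i+j}$. We modify the measures of \cite{laff-jncg,liao} so that no division by $2$ is needed. Consider the following elements of $H$:
$$h_1(x,y,z)=\begin{pmatrix}1&0&x&z\\&1&y&x\\&&1&0\\&&&1\end{pmatrix},\qquad h_2(x,y,z)=\begin{pmatrix}1&x&y&z\\&1&0&y\\&&1&-x\\&&&1\end{pmatrix}.$$
Let $[\cdot]$ denote the polynomial part, and let $\Delta_l$ be the difference of the uniform measures on the polynomials of degree $l$ and of degree $l+1$. If $\hat\Delta_l(\zeta)\neq0$, then the character $\zeta$ is trivial on the polynomials of degree $<l$, but not on those of degree $\leq l+1$.

\emph{First move.} Let $j<i$. Take $x,y,z$ uniform with $\deg x<i$, $\deg y=i$ and $\deg z=j$. Then $h_1(x,y,[x^2/y]+z)$ has label $(i,j)$. Let $f$ be the difference of its laws for $j$ and for $j+1$. The $h_1$ form an abelian group. At a character with $z$-component $\zeta$, Cauchy--Schwarz in $y$ gives
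$$|\hat f|^2\leq|\hat\Delta_j(\zeta)|^2\;\E_{x,x'}\big|\E_y\,\zeta([(x^2-x'^2)/y])\big|.$$
The unit $t^i/y$ of $\F_q[[1/t]]$ is uniformly distributed modulo $t^{-i-1}$. So if $\deg(x^2-x'^2)\geq i+j+2$, the law of $[(x^2-x'^2)/y]$ is invariant under adding polynomials of degree $\leq j+1$. Such a pair $(x,x')$ contributes nothing. For the other pairs, one of $x\pm x'$ has degree $\leq(i+j+1)/2$, which has probability $\lesssim q^{-(i-j)/2}$. Thus $\|f\|_*\lesssim q^{-(i-j)/4}$.

\emph{Second move.} Let $j\geq2$ and $m=\lfloor(i+j)/2\rfloor$. Let $\iota=1$ if $i+j$ is even, and $\iota=h_1(0,t,0)$ otherwise. Take $x,y$ uniform with $\deg x=m$ and $\deg y<m$. Inspection of the minors shows that $\iota h_2(x,y,z)$ has label $(i,j)$ if $\deg z=i$, and label $(i+1,j-1)$ if $\deg z=i+1$. Let $f'$ be the difference of the two laws.

Since $h_2(x,y,z)=h_2(x,0,0)h_2(0,y,z-xy)$, \eqref{cs} gives
$$\|f'\|_*^2\leq\sup_{\xi,\zeta}|\hat\Delta_i(\zeta)|^2\;\E_x|\E_y\,\xi(y)\zeta(-xy)|^2.$$
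Suppose that $\hat\Delta_i(\zeta)\neq0$ and that the inner average is non-zero for both $x$ and $x'$. Then $\zeta((x-x')y)=1$ whenever $\deg y<m$. This forces $\deg(x-x')\leq i+1-m$. Otherwise these products, together with the polynomials of degree $<i$, would generate all polynomials of degree $\leq i+1$. So the contributing $x$ have proportion $\lesssim q^{i-2m}$, and $\|f'\|_*\lesssim q^{-j/2}$.

As $H$ is amenable, we conclude that
\begin{align*}
|c(i,j)-c(i,j+1)|&\lesssim q^{\kappa si-(i-j)/4},\\
|c(i,j)-c(i+1,j-1)|&\lesssim q^{\kappa si-j/2}.
\end{align*}
We use the first move when $j\leq2i/3$ and the second when $j\geq i/3$. Each then costs $\lesssim q^{-\eps i}$. Any label $(i,j)$ with $i$ large is joined to some $(i',\lfloor i'/2\rfloor)$, $i'\geq i$, by $O(i)$ such moves. Two consecutive labels of this form are joined by at most three moves. \qed

\end{document}
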